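\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand*{\bydef}{\overset{\rm def}{=}}
\newcommand*{\norm}[1]{\left\Vert #1\right\Vert}
\renewcommand*{\div}{\operatorname{div}}

\title[Unconditional non-relativistic limit]{The unconditional non-relativistic limit of the Navier--Stokes--Maxwell system, with an application to nematic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that finite-energy solutions of the three-dimensional Navier--Stokes--Maxwell system, and of its two-fluid version, converge to weak solutions of the magnetohydrodynamic system as the speed of light tends to infinity. The only assumption is a bound on the initial energy. This removes the condition on the very high frequencies of the magnetic field required by Ars\'enio, Ibrahim and Masmoudi. A localized Lyapunov functional confines the high-frequency magnetic energy to a set of small capacity, and a new family of solenoidal cut-off functions shows that such a set exerts no force on a viscous fluid.

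The same cut-off functions show that the elastic force has no defect in the Ginzburg--Landau approximation of the simplified Ericksen--Leslie system. We obtain global weak solutions in three dimensions, with the force in non-conservative form, without any restriction on the range of the initial director.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and state of the art}

We consider a viscous plasma in $\R^3$, with velocity $u$, electric field $E$, magnetic field $B$ and current $j$, governed by
\begin{equation}\label{NSM}
\begin{cases}
\partial_tu+\div(u\otimes u+\eps^2j\otimes j)=\nu\Delta u-\nabla p+j\times B,&\div u=0,\\
\frac1c\partial_tE-\nabla\times B=-j,\\
\frac1c\partial_tB+\nabla\times E=0,&\div B=0.
\end{cases}
\end{equation}
The system is closed by one of three versions of Ohm's law, in which $\PP$ is Leray's projector:
\begin{equation}\label{Ohm}
\begin{aligned}
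\text{\tiny(general, $\eps=0$)}\quad&\tfrac1\sigma j=cE+u\times B,\\
\text{\tiny(solenoidal, $\eps=0$)}\quad&\tfrac1\sigma j=cE+\PP(u\times B),\\
\text{\tiny(two-fluid, $\eps>0$)}\quad&\eps^2\big(\partial_tj+\PP\div(u\otimes j+j\otimes u)-\nu\Delta j\big)+\tfrac1\sigma j=cE+\PP(u\times B).
\end{aligned}
\end{equation}
In the last two cases we impose $\div E=\div j=0$. The viscosity $\nu>0$ and the conductivity $\sigma>0$ are fixed, and $c$ is the speed of light. For $\eps=0$ this is the Navier--Stokes--Maxwell (NSM) system. For $\eps>0$ it describes two oppositely charged fluids with velocities $u\pm\eps j$. With $\mathcal E\bydef\frac12\norm{(u,\eps j,E,B)}_{L^2}^2$, the energy inequality reads
\begin{equation}\label{energy}
\mathcal E(t)+\int_0^t\Big(\nu\norm{\nabla(u,\eps j)}_{L^2}^2+\tfrac1\sigma\norm j_{L^2}^2\Big)d\tau\le\mathcal E(0).
\end{equation}
Letting formally $c\to\infty$ and $\eps\to0$ gives $j=\nabla\times B$ and
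\begin{equation}\label{MHD}\tag{MHD}
\begin{cases}
\partial_tu+u\cdot\nabla u=\nu\Delta u-\nabla p+(\nabla\times B)\times B,&\div u=0,\\
\partial_tB=\frac1\sigma\Delta B+\nabla\times(u\times B),&\div B=0.
\end{cases}
\end{equation}
Our main objective is to justify this limit from \eqref{energy} alone. The difficulty is that $j$ and $B$ are only bounded in $L^2_{t,x}$, so that the Lorentz force is a product of two weakly convergent sequences.

\medskip\noindent\textbf{Existence of solutions.}
For $\eps>0$, global solutions satisfying \eqref{energy} exist for all data of finite energy \cite{AIM,GISY}. For $\eps=0$, Masmoudi \cite{M} solved the planar problem for fields in $H^s$, $s>0$. In three dimensions, global solutions are known for small data in $\dot H^{1/2}$ \cite{GIM,HIS}, and for arbitrary $u_0\in L^2$ when the electromagnetic field is small in $\dot H^s$, $\frac12\le s<\frac32$ \cite{AG}. The general case is open, because of the Lorentz force. When the velocity is prescribed, this force can indeed develop a defect \cite{Yu}.

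\medskip\noindent\textbf{The non-relativistic limit.}
The closest result to ours is due to Ars\'enio, Ibrahim and Masmoudi \cite{AIM}. They derived \eqref{MHD} by a frequency analysis of Maxwell's equations which treats all frequencies of $B$ below a threshold growing with $c$. The remaining frequencies must carry no energy in the limit. This is an assumption when $\eps=0$, and it is replaced by a restriction on the relative size of $\eps$ and $c$ when $\eps>0$. Later justifications of the limit rely on additional regularity, combined with dimension two, symmetry or smallness; see \cite{AG,AHH,AH,KLN,HIS}. To the best of our knowledge, the problem has remained open in the energy class.

The obstacle is physical. Waves are damped where $|u|<c$. But a wave packet which drags a tiny region of fluid at the speed of light produces almost no current, and nothing in \eqref{energy} prevents it from carrying energy of order one.

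\medskip\noindent\textbf{Nematic flows.}
A force with the same structure appears in the simplified Ericksen--Leslie system. For a director $d$ with values in $\mathbb S^2$, it reads
\begin{equation}\label{EL}
\begin{cases}
\partial_tu+u\cdot\nabla u=\Delta u-\nabla p-(\nabla d)^{T}h,\qquad\div u=0,\\
h\bydef\partial_td+u\cdot\nabla d=\Delta d+|\nabla d|^2d.
\end{cases}
\end{equation}
Lin and Liu \cite{LL} solved its Ginzburg--Landau approximation and left open the passage to the limit. In two dimensions, global weak solutions were built in \cite{LLW}, and the limit was taken in \cite{K}. In three dimensions, Lin and Wang \cite{LW} succeeded when $d_0$ takes values in a hemisphere, which excludes concentration. For general data, we know only of generalized solutions in which a defect measure acts on the fluid \cite{La}.

\medskip\noindent\textbf{Aim and contribution of the paper.}
Theorem \ref{thm:MHD} establishes the limit towards \eqref{MHD} unconditionally. Its starting point is the Lyapunov functional of Houamed, Ibrahim and Said-Houari \cite{HIS}, whose corrector $-\frac1c\operatorname{Re}\langle i\xi\times\widehat E,\widehat B\rangle$ reveals a dissipation of $B$ that is uniform in $c$. They use it for small solutions. We show that, once localized in space by a weight built from the solution, it applies to all solutions of finite energy. The part of the field that escapes the weight is handled by a cancellation lemma. As a second application of that lemma, Theorem \ref{thm:EL} gives global weak solutions of \eqref{EL} in three dimensions.

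\section{Statement and discussion of the main results}

A \emph{finite-energy solution} of \eqref{NSM}--\eqref{Ohm} is a distributional solution on $\R^+\times\R^3$ such that $(u,\eps j,E,B)$ is weakly continuous in time with values in $L^2$ and \eqref{energy} holds for all $t\ge0$.

\begin{theorem}\label{thm:MHD}
Let $c_n\to\infty$ and $0\le\eps_n\to0$. Let $(u_n,E_n,B_n,j_n)$ be finite-energy solutions of \eqref{NSM}, with any of the laws \eqref{Ohm}, such that $\sup_n\mathcal E_n(0)<\infty$. Then, along a subsequence,
\[
u_n\to u\ \text{ in }L^2_{\rm loc},\qquad(E_n,B_n)\overset*\rightharpoonup(0,B)\ \text{ in }L^\infty_tL^2,\qquad j_n\rightharpoonup\nabla\times B\ \text{ in }L^2_{t,x},
\]
and
\begin{equation}\label{force}
j_n\times B_n\to(\nabla\times B)\times B\quad\text{in }\mathcal D'((0,\infty)\times\R^3).
\end{equation}
The pair $(u,B)$ is a weak solution of \eqref{MHD}, its initial datum is the weak limit of $(u_n,B_n)(0)$, and, for all $t\ge0$,
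\[
\tfrac12\norm{(u,B)(t)}_{L^2}^2+\int_0^t\Big(\nu\norm{\nabla u}_{L^2}^2+\tfrac1\sigma\norm{\nabla B}_{L^2}^2\Big)d\tau\le\liminf_{n\to\infty}\mathcal E_n(0).
\]
For the solenoidal and two-fluid laws, moreover, $(E_n,B_n)\to(0,B)$ strongly in $L^2_{\rm loc}(\R^+\times\R^3)$.
\end{theorem}

\begin{remark}
The data need not converge strongly or be well prepared. If $(u_n,\eps_nj_n,E_n,B_n)(0)$ does converge strongly to $(u_0,0,0,B_0)$, the limit is a Leray solution. The last assertion shows that the absence of high-frequency energy, assumed in \cite{AIM}, holds automatically on compact sets.
\end{remark}

\begin{remark}
No relation between $\eps_n$ and $c_n$ is required. By a diagonal argument, one may therefore let $\eps\to0$ first. For fixed $c$ this produces, for all data, solutions of the solenoidal NSM system up to a possible defect in the Lorentz force. Whether or not that defect is present, these solutions converge to solutions of \eqref{MHD} as $c\to\infty$.
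\end{remark}

We turn to \eqref{EL}, posed in a smooth bounded domain $\Omega\subset\R^3$ with $u=0$ and $d=d_0$ on $\partial\Omega$.

\begin{theorem}\label{thm:EL}
Let $u_0\in L^2(\Omega)$ be divergence free and tangent to $\partial\Omega$, and let $d_0\in H^1(\Omega;\mathbb S^2)$ have trace in $H^{3/2}(\partial\Omega)$. Then \eqref{EL} has a global distributional solution with data $(u_0,d_0)$ such that
\[
u\in L^\infty_tL^2\cap L^2_tH^1_0,\qquad d\in L^\infty_tH^1(\Omega;\mathbb S^2),\qquad h\in L^2_{t,x},
\]
and, for almost all $t\geq 0$,
\[
\tfrac12\norm{(u,\nabla d)(t)}_{L^2}^2+\int_0^t\norm{(\nabla u,h)}_{L^2}^2d\tau\le\tfrac12\norm{(u_0,\nabla d_0)}_{L^2}^2.
\]
Every weak limit of the Ginzburg--Landau approximations \eqref{GL} is such a solution.
\end{theorem}

\begin{remark}\label{rk:stress}
In \eqref{EL} the force is the integrable function $-(\nabla d)^Th$. In \cite{LW} it is written as $-\div(\nabla d\odot\nabla d)$. The two differ by a gradient wherever $d(t)$ is locally in $H^2$. We do \emph{not} prove that they do so across the singular set, and the problem in that conservative form remains open. This is a question about the director alone, related to the fact that weak limits of stationary harmonic maps need not be stationary \cite{DLL}.
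\end{remark}

\medskip\noindent\textbf{Strategy of proof and limitations.}
Let $P$ be the Newtonian potential of the electromagnetic energy density. Where $P\ll c^2$, Hardy's inequality shows that $u\times B$ is small compared with $c$. The localized corrector then proves that the high frequencies of $B$ vanish there in the limit.

The set where $P\gg c$ has small capacity, so a viscous fluid should offer no resistance to a force supported on it. To prove this we need a \emph{solenoidal} test function which is small in $\dot H^1$, bounded, and uniformly close to a given vector on that set. Leray's projector usually destroys the last two properties. We show that it almost preserves them for potentials that are elongated in the direction of the vector (Lemma \ref{lem:cutoff}). The two regions overlap, which concludes the argument.

The scheme is in the spirit of the concentration-cancellation of DiPerna and Majda \cite{DM}, used for planar nematics in \cite{K}, and of the test functions used for Stokes flows past small obstacles \cite{A}. We have not found Lemma \ref{lem:cutoff} in the literature. For nematics, the role of the corrector is played by small-energy regularity.

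Our method does not construct solutions of the NSM system for fixed $c$. For the general Ohm's law we obtain \eqref{force}, but not the strong convergence of the field.

\section{Preliminaries}

\subsection{Notation}
We write $\norm\cdot$ for the norm of $L^2_x$, $\norm\cdot_p$ for that of $L^p_x$, $(\ee_i)$ for the canonical basis, and $\QQ\bydef\operatorname{Id}-\PP$. The operator $S_\lambda$ is the multiplier $\chi(D/\lambda)$, where $\chi\in C_c^\infty$ equals $1$ on the unit ball. For $0<\eta\le1$ and $i\in\{1,2,3\}$, set
\[
G_{\eta,i}(x)\bydef\Big(\eta^2x_i^2+\sum_{k\ne i}x_k^2\Big)^{-\frac12},\qquad\text{so that}\qquad|x|^{-1}\le G_{\eta,i}\le\eta^{-1}|x|^{-1}.
\]
The change of variable $x_i\mapsto\eta x_i$ turns $G_{\eta,i}$ into the Newtonian kernel.

\subsection{Classical tools}
We use the following results.
\begin{enumerate}
\item Multipliers satisfying Mikhlin's conditions to all orders are bounded on $L^2(w\,dx)$ for $w\in A_2$, with a norm controlled by the Mikhlin and $A_2$ constants \cite[Chapter V]{St}.
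\item One has $\norm{[\PP,a]b}\le C\norm a_{BMO}\norm b$ \cite{CRW}.
\item On any ball there is a linear operator $\mathcal B$, defined on functions $g$ of zero mean, such that $\div\mathcal Bg=g$, $\mathcal Bg\in W^{1,p}_0$ and $\norm{\nabla\mathcal Bg}_p\le C_p\norm g_p$ for $1<p<\infty$ \cite[Chapter III]{G}.
\item A nonnegative superharmonic function on $\R^3$ lying below the potential of a measure is itself the potential of a nonnegative measure, of no larger mass \cite[Chapter I]{L}.
\end{enumerate}

\subsection{Newtonian potentials as weights}
The next lemma is classical.

\begin{lemma}\label{lem:hardy}
Let $0\le\mu\in L^1(\R^3)$ be nonzero and $P=|x|^{-1}*\mu$. For all $v\in H^1(\R^3)$,
\[
4\pi\int|v|^2\frac\mu P\le\norm{\nabla v}^2,\qquad\norm{v\nabla\log P}\le2\norm{\nabla v}.
\]
The second bound holds for $G_{\eta,i}*\mu$ with a constant $C_\eta$. Moreover, $(1+P)^{-1}\in A_2$ with a universal constant.
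\end{lemma}

\begin{proof}
For smooth $\mu$ and $v\in C_c^\infty$, multiplying $-\Delta P=4\pi\mu$ by $|v|^2/P$ gives
\[
4\pi\int|v|^2\frac\mu P+\norm{v\nabla\log P}^2\le2\norm{\nabla v}\norm{v\nabla\log P}.
\]
Both bounds follow, and they extend by mollification and Fatou's lemma. The anisotropic case follows by changing variables. Finally, $1+P$ is superharmonic, so it dominates its centered maximal function. It thus belongs to $A_1\subset A_2$, and $A_2$ is stable under $w\mapsto w^{-1}$.
\end{proof}

\section{Solenoidal cut-off functions}

\begin{lemma}\label{lem:cutoff}
Let $0<\eta\le\frac12$, $\Lambda>0$ and $0\le\mu\in L^1(\R^3)$. Set
\[
\phi\bydef\min\big\{1,\Lambda^{-1}G_{\eta,i}*\mu\big\},\qquad V\bydef\PP(\phi\,\ee_i).
\]
Then
\begin{equation}\label{pointwise}
|V-\phi\,\ee_i|\le2\eta\,\phi\quad\text{almost everywhere},
\end{equation}
and
\begin{equation}\label{small}
\norm{\nabla(\phi,V)}^2+\norm{(\phi,V)}_6^2\le C_\eta\Lambda^{-1}\norm\mu_1.
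\end{equation}
\end{lemma}

\begin{proof}
Take $i=1$, and write $G_\eta=G_{\eta,1}$ and $\rho=(x_2^2+x_3^2)^{1/2}$. In the variables $(\eta x_1,x_2,x_3)$ the function $\phi$ is superharmonic. Hence $\phi=G_\eta*m$ for a measure $m\ge0$ of mass at most $\Lambda^{-1}\norm\mu_1$. Since $\norm{\nabla\phi}^2\le C_\eta\int\phi\,dm$ and $\phi\le1$, we obtain \eqref{small}.

Consider the function
\[
\Xi(x)\bydef\eta\log\frac{\eta x_1+\sqrt{\eta^2x_1^2+\rho^2}}{x_1+\sqrt{x_1^2+\rho^2}}.
\]
It is odd in $x_1$, homogeneous of degree zero and smooth away from the origin. Differentiating,
\[
\partial_1\Xi=\eta(\eta G_\eta-G_1),\qquad\rho\,\partial_\rho\Xi=\eta x_1(G_1-\eta G_\eta).
\]
Since $\partial_1G_\eta=-\eta^2x_1G_\eta^3$ and $\partial_\rho G_\eta=-\rho G_\eta^3$, it follows that
\begin{equation}\label{Xi}
\Delta\Xi=(1-\eta^2)\eta^2x_1G_\eta^3=-(1-\eta^2)\partial_1G_\eta.
\end{equation}
This holds in $\mathcal D'(\R^3)$, because $\nabla\Xi$ is homogeneous of degree $-1$.

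From $\eta G_\eta\le G_1\le G_\eta$ we get $|\partial_1\Xi|\le\eta G_\eta$. From $|x_1|G_1\le1$ and $G_\eta^{-1}\le\eta|x_1|+\rho$ we get
\[
|\partial_\rho\Xi|\le\frac\eta\rho\big(1-\eta|x_1|G_\eta\big)\le\eta G_\eta.
\]
Thus the curl-free field $Z\bydef-(1-\eta^2)^{-1}\nabla\Xi*m$ satisfies $|Z|\le\sqrt2\,\eta(1-\eta^2)^{-1}\phi\le2\eta\phi$. In particular $Z\in L^6$. By \eqref{Xi}, $\div Z=\partial_1\phi$. Therefore $Z=\QQ(\phi\,\ee_1)$, which proves \eqref{pointwise}.
\end{proof}

\section{The non-relativistic limit}

This section contains the proof of Theorem \ref{thm:MHD}. We fix $T>0$, drop the index $n$, and denote limits by a bar. Space-time integrals are taken over $(0,T)\times\R^3$. Constants $C$ may depend on $\nu$, $\sigma$, $T$, the energy bound and the test function. The symbol $o(1)$ refers to $n\to\infty$, with all other parameters fixed.

\subsection{Weak limits}
Set $\widetilde E=\PP E$ and $\widetilde\jmath=\PP j$. For each of the three laws,
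\begin{equation}\label{proj}
\tfrac1c\partial_t\widetilde E=\nabla\times B-\widetilde\jmath,\qquad\tfrac1c\partial_tB=-\nabla\times\widetilde E,\qquad c\widetilde E=\eps^2\partial_tj+R,
\end{equation}
where
\[
R\bydef\PP\Big(\tfrac1\sigma j-u\times B+\eps^2\div(u\otimes j+j\otimes u)-\nu\eps^2\Delta j\Big).
\]
By \eqref{energy} and Sobolev's inequality, $(u,\eps j)$ is bounded in $L^{8/3}_tL^4$, $u\times B$ is bounded in $L^2_tL^{3/2}$, and $j\times B$ is bounded in $L^2_tL^1$. Hence $\partial_tu$ and $R$ are bounded in $L^{4/3}_tH^{-2}$. Moreover,
\[
\partial_t(B+\eps^2\nabla\times j)=-\nabla\times R,\qquad\eps^2j\to0\ \text{ in }L^\infty_tL^2.
\]
By the Aubin--Lions lemma and Ascoli's theorem, we may assume that $u\to\bar u$ in $L^2_{\rm loc}$, that $(u,B)(t)\rightharpoonup(\bar u,\bar B)(t)$ for every $t$, and that
\begin{equation}\label{low}
S_KB\to S_K\bar B\quad\text{in }L^2_{\rm loc},\text{ for every }K\ge1.
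\end{equation}
Ohm's law gives $E\rightharpoonup0$, and Amp\`ere's equation gives $j\rightharpoonup\bar\jmath=\nabla\times\bar B$. The induction equation and the energy inequality for $(\bar u,\bar B)$ follow at once. Since $\eps^2j\otimes j\to0$ in $L^1_{t,x}$, the momentum equation will follow from \eqref{force}. The bound on $j\times B$ in $L^2_tL^1$ then allows test functions that do not vanish at $t=0$.

\subsection{A localized Lyapunov functional}
Let $e\bydef\frac12(|\widetilde E|^2+|B|^2)$ and $W\bydef\widetilde E\times B$. Then $|W|\le e$, and mollifying \eqref{proj} in space yields
\begin{equation}\label{poynting}
\partial_te+c\div W=-c\,\widetilde\jmath\cdot\widetilde E.
\end{equation}
We introduce
\[
P\bydef|x|^{-1}*e,\qquad\Lambda_1\bydef c^{4/3},\qquad\Lambda_2\bydef c^{5/3},\qquad N\bydef\log(\Lambda_2/\Lambda_1),
\]
and the weight
\[
\psi\bydef\min\Big\{1,\frac1N\Big(\log\frac{\Lambda_2}P\Big)_+\Big\}.
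\]
Thus $\psi=1$ where $P\le\Lambda_1$, and $\psi=0$ where $P\ge\Lambda_2$.

Fix $K\ge1$. If $\eps>0$, put $\lambda=K/\eps$. If $\eps=0$, choose $\lambda\ge K$ so large that $\norm{B-S_\lambda B}_{L^2_{t,x}}\le1/c$. We split
\[
B=S_KB+\Pi B+(B-S_\lambda B),\qquad\Pi\bydef S_\lambda-S_K.
\]

\begin{proposition}\label{prop:diss}
One has $\displaystyle\iint\psi\,|\Pi B|^2\le\frac CK+o(1)$.
\end{proposition}

\begin{proof}
Introduce the generalized vector potential $A\bydef\nabla\times(-\Delta)^{-1}\Pi B+\eps^2\Pi j$. By \eqref{proj} and \eqref{energy},
\begin{equation}\label{A}
\begin{gathered}
\partial_tA=-\Pi R,\qquad\nabla\times A=\Pi B+\eps^2\nabla\times\Pi j,\\
\norm A\le C(K^{-1}+\eps),\qquad\norm{\nabla A}\le C(1+\eps^2\norm{\nabla j}).
\end{gathered}
\end{equation}
Our corrector is
\[
F_c(t)\bydef\frac1c\int\psi\,\Pi\widetilde E\cdot A\,dx,\qquad|F_c|\le\frac Cc.
\]
For $\psi=1$ and $\eps=0$ it is, up to sign, the corrector of \cite{HIS} integrated against a weight in frequency. All fields in $F_c$ except $\psi$ have bounded spectrum, and $\psi$ is a Lipschitz function of $P\in W^{1,1}_{\rm loc}$. Differentiating and integrating by parts, we find
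\begin{equation}\label{Lyap}
\begin{aligned}
\int\psi|\Pi B|^2={}&F_c'-\eps^2\int\psi\,\Pi B\cdot\nabla\times\Pi j+\int\psi\,\Pi\widetilde\jmath\cdot A\\
&-\int\Pi B\cdot(\nabla\psi\times A)-\frac1c\int\partial_t\psi\,\Pi\widetilde E\cdot A+\frac1c\int\psi\,\Pi\widetilde E\cdot\Pi R.
\end{aligned}
\end{equation}
After integration in time, the first line is bounded by $C(c^{-1}+\eps+K^{-1})$. We treat the other three terms in turn.

By Lemma \ref{lem:hardy}, $\norm{A\nabla\psi}\le2N^{-1}\norm{\nabla A}$. Since $N\to\infty$, the first of them contributes $o(1)$.

Next, \eqref{poynting} gives
\[
\tfrac1c\partial_tP=-\sum_k\partial_k(P_k-2P)-|x|^{-1}*(\widetilde\jmath\cdot\widetilde E),\qquad P_k\bydef|x|^{-1}*(2e+W_k).
\]
Each $P_k$ is the potential of a nonnegative function, and $P\le P_k\le3P$. Lemma \ref{lem:hardy} therefore yields $\norm{AP^{-1}\nabla(P_k-2P)}\le10\norm{\nabla A}$. For the source term, the Cauchy--Schwarz and Hardy inequalities give
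\[
\big||x|^{-1}*(\widetilde\jmath\cdot\widetilde E)\big|^2\le2P\,\big(|x|^{-1}*|\widetilde\jmath|^2\big),\qquad\sup_y\int\frac{|A(x)|^2}{|x-y|}dx\le2\norm A\norm{\nabla A}.
\]
Since $|\partial_t\psi|\le N^{-1}P^{-1}|\partial_tP|\,\mathbf 1_{\{P\ge\Lambda_1\}}$, we obtain
\[
\tfrac1c\norm{A\,\partial_t\psi}\le\frac CN\Big(\norm{\nabla A}+\Lambda_1^{-\frac12}\norm j\norm A^{\frac12}\norm{\nabla A}^{\frac12}\Big).
\]
So the second term contributes $o(1)$ as well.

Finally, $\psi^2\le2\Lambda_2(1+P)^{-1}$, and $\Pi\PP$ satisfies Mikhlin's conditions uniformly. By Lemma \ref{lem:hardy} and $|B|^2\le2e$,
\[
\norm{\psi\,\Pi\PP(u\times B)}^2\le C\Lambda_2\int\frac{|u|^2e}{1+P}\le C\Lambda_2\norm{\nabla u}^2.
\]
The other parts of $\Pi R$ are controlled by Bernstein's inequality and $\eps\lambda\le K$. Altogether,
\[
\norm{\psi\,\Pi R}\le C\Big(\Lambda_2^{\frac12}\norm{\nabla u}+\norm j+K\norm u_4\norm{\eps j}_4+K\norm{\eps\nabla j}\Big).
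\]
The last term of \eqref{Lyap} thus contributes at most $C(\Lambda_2^{1/2}+K)/c=o(1)$.
\end{proof}

\subsection{Cancellation of the concentrated force}
Fix $i\in\{1,2,3\}$, $0<\eta\le\frac12$ and a scalar function $\varphi\in C_c^\infty((0,T)\times\R^3)$. Set
\[
\phi\bydef\min\big\{1,\Lambda_1^{-1}G_{\eta,i}*e\big\}.
\]
Since $G_{\eta,i}*e\ge P$, we have $0\le1-\phi\le\psi$. By \eqref{small}, $\phi\to0$ in $L^\infty_t(\dot H^1\cap L^6)$.

\begin{proposition}\label{prop:cancel}
One has $\displaystyle\Big|\iint(j\times B)_i\,\varphi\,\phi\Big|\le C\eta+o(1)$.
\end{proposition}

\begin{proof}
Let $\Phi\bydef\varphi\phi\,\ee_i$. Write $\phi\,\ee_i=V+Z$, with $V$ as in Lemma \ref{lem:cutoff}. As $\div V=0$ and $\nabla\times Z=0$,
\[
\QQ\Phi=\varphi Z+\nabla\Delta^{-1}(\nabla\varphi\cdot V)+\nabla\times\Delta^{-1}(\nabla\varphi\times Z).
\]
The kernel $|x|^{-2}$ is locally in $L^{6/5}$, so \eqref{pointwise} gives
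\begin{equation}\label{Qphi}
\norm{\QQ\Phi}_{L^\infty_{t,x}}\le2\eta\norm\varphi_{L^\infty_{t,x}}+C\norm\phi_{L^\infty_tL^6}\le C\eta+o(1).
\end{equation}
For the same reason, \eqref{poynting} implies
\[
\norm{\varphi\,\partial_t\phi}_{6/5}\le C_\eta\frac c{\Lambda_1}\big(\norm e_1+\norm j\norm E\big).
\]
Since $c/\Lambda_1\to0$, it follows that $\partial_t\Phi\to0$ in $L^2_tL^{6/5}$. Also $\nabla\Phi\to0$ in $L^\infty_tL^2$.

We test the momentum equation with $\PP\Phi$, which is legitimate after a mollification in space. Using $\div u=0$, we get
\[
\iint(j\times B)\cdot\PP\Phi=\iint\Big(-u\cdot\partial_t\Phi+\big(\nu\nabla u-u\otimes u-\eps^2j\otimes j\big):\nabla\PP\Phi\Big).
\]
The right-hand side is $o(1)$, because $u$ is bounded in $L^2_tL^6$ and the tensor is bounded in $L^{4/3}_tL^2$. We conclude by \eqref{Qphi} and the bound on $j\times B$ in $L^1_{t,x}$.
\end{proof}

\subsection{Conclusion}
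\begin{proof}[Proof of Theorem \ref{thm:MHD}]
We insert the splitting of $B$ into $\iint(j\times B)_i\,\varphi(1-\phi)$.

The field $S_KB$ is uniformly bounded, and $\phi\to0$ in $L^\infty_tL^6$. By \eqref{low}, the contribution of $S_KB$ converges to $\iint(\bar\jmath\times S_K\bar B)_i\,\varphi$.

Since $(1-\phi)^2\le\psi$, Proposition \ref{prop:diss} bounds the contribution of $\Pi B$ by $CK^{-1/2}+o(1)$.

The contribution of $B-S_\lambda B$ is $o(1)$ if $\eps=0$. If $\eps>0$, we use $|\nabla\phi|\le|\nabla\log(G_{\eta,i}*e)|$ and Lemma \ref{lem:hardy} to bound it by
\[
\int_0^T\norm{B-S_\lambda B}_{\dot H^{-1}}\norm{\nabla\big(\varphi(1-\phi)j\big)}dt\le C_\eta\frac\eps K\int_0^T\norm{\nabla j}dt\le\frac{C_\eta}K.
\]
Together with Proposition \ref{prop:cancel}, this gives
\[
\limsup_{n\to\infty}\Big|\iint\big(j\times B-\bar\jmath\times S_K\bar B\big)_i\,\varphi\Big|\le C\eta+C_\eta K^{-\frac12}.
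\]
Letting $K\to\infty$ and then $\eta\to0$ proves \eqref{force}.

It remains to prove the strong convergence when $\div E=0$. In that case Maxwell's equations give
\[
j\times B=\div\big(E\otimes E+B\otimes B-e\operatorname{Id}\big)-\tfrac1c\partial_t(E\times B).
\]
Let $\mathcal R$ be a weak limit of $E\otimes E+(B-\bar B)\otimes(B-\bar B)$. It is a nonnegative matrix-valued measure, of finite mass on $(0,T)\times\R^3$. By \eqref{force},
\[
\div\big(\mathcal R-\tfrac12(\operatorname{tr}\mathcal R)\operatorname{Id}\big)=0.
\]
We test this with $\vartheta(t)\chi(x/r)\,x$, where $\vartheta\in C_c^\infty(0,T)$, and let $r\to\infty$. We obtain $-\frac12\int\vartheta\,d(\operatorname{tr}\mathcal R)=0$. Hence $\mathcal R=0$. Since the energy is bounded uniformly in time, $(E,B)\to(0,\bar B)$ in $L^2_{\rm loc}(\R^+\times\R^3)$.
\end{proof}

\section{Global weak solutions for nematic flows}

For $\ell>0$, the Ginzburg--Landau approximation of \eqref{EL} is
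\begin{equation}\label{GL}
\begin{cases}
\partial_tu+u\cdot\nabla u=\Delta u-\nabla p-(\nabla d)^Th,\qquad\div u=0,\\
h\bydef\partial_td+u\cdot\nabla d=\Delta d+\ell^{-2}(1-|d|^2)d.
\end{cases}
\end{equation}
In this section $e\bydef\frac12|\nabla d|^2+\frac1{4\ell^2}(1-|d|^2)^2$. For the data of Theorem \ref{thm:EL}, the system \eqref{GL} has a global weak solution such that $|d|\le1$, $d\in L^2_{\rm loc}(\R^+;H^2)$ and
\[
\int_\Omega\big(\tfrac12|u|^2+e\big)(t)\,dx+\int_0^t\norm{(\nabla u,h)}^2d\tau\le\tfrac12\norm{(u_0,\nabla d_0)}^2;
\]
see \cite{LL,LW}. We set $\theta(t,x,r)\bydef r^{-1}\int_{B(x,r)}e(t,y)\,dy$. The facts we need at a fixed time, and the constants $\delta_0$ and $\alpha$, are provided by Lemma \ref{lem:reg} in the appendix.

The density $e$ obeys no usable analogue of \eqref{poynting}. We use instead that each frequency of $d$ is frozen for much longer than its parabolic time, and we build the test function one range of frequencies at a time.

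\begin{proof}[Proof of Theorem \ref{thm:EL}]
The derivative $\partial_td$ is bounded in $L^2_tL^{3/2}$. Along a sequence $\ell\to0$, therefore, $u\to\bar u$ and $d\to\bar d$ in $L^2_{t,x}$ on bounded time intervals. Moreover $|\bar d|=1$ and $h\rightharpoonup\bar h=\partial_t\bar d+\bar u\cdot\nabla\bar d$. The identity $d\times h=\div(d\times\nabla d)$ passes to the limit. As in \cite{C}, it is equivalent to the second equation of \eqref{EL}. The data and the energy inequality are preserved. It remains to prove that
\begin{equation}\label{goal}
\iint\varphi\,h\cdot\partial_id\to\iint\varphi\,\bar h\cdot\partial_i\bar d\qquad\text{for all }\varphi\in C_c^\infty((0,T)\times\Omega).
\end{equation}

Fix $\eta\le\frac12$ and $M\ge1$, and then a large integer $k_0$. Constants $C$ are independent of $\ell$, $\eta$, $M$, $k_0$ and of the integer $L$ introduced below. Constants $C_*$ may depend on $\eta$ and $M$. Set
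\[
\mathcal G\bydef\{t\in(0,T+1):\norm{h(t)}^2\le M\}.
\]
Let $\mathcal G'$ be the set of $t\in(0,T)$ such that $|(t,t+\tau)\setminus\mathcal G|\le\tau/4$ for all $\tau<1$. By the maximal inequality, $|(0,T)\setminus\mathcal G'|\le C/M$. For $q\ge0$, put
\[
k_q\bydef(1.1)^qk_0,\qquad s_q\bydef2^{-0.9k_q},\qquad r_q\bydef2^{-0.95k_q},\qquad\Lambda_q\bydef k_q^{1/2}.
\]
Let $\varrho_r$ be a standard radial mollifier supported in $B(0,r)$.

\medskip\noindent\emph{Step 1. Local cut-off functions.}
For each $q$, take a smooth partition of unity $(\chi_Q)$ subordinate to the cylinders
\[
Q=\{|t-t_Q|<s_q^2,\ |x-x_Q|<2s_q\},\qquad(t_Q,x_Q)\in s_q^2\mathbb Z\times s_q\mathbb Z^3,
\]
with the natural bounds on derivatives. We keep only the cylinders contained in a fixed compact neighborhood of $\operatorname{supp}\varphi$. Define
\[
\mu_Q\bydef\varrho_{r_q}*\Big(\mathbf 1_{B(x_Q,3s_q)}\,s_q^{-2}\int_{\mathcal G\cap\{|t-t_Q|<2s_q^2\}}e\,dt\Big).
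\]
Let $\phi_Q$ and $V_Q$ be given by Lemma \ref{lem:cutoff} with $\mu=\mu_Q$ and $\Lambda=\Lambda_q$. These functions do not depend on time.

For fixed $t_Q$, the masses $\norm{\mu_Q}_1$ have a sum bounded by $C$. By Lemma \ref{lem:reg}(i), $\theta\le C_*$ near the support of $\varphi$ when $t\in\mathcal G$. Consequently,
\[
\norm{\mu_Q}_1\le C_*s_q,\qquad|\nabla\phi_Q|\le C_*r_q^{-1}.
\]
Using the operator $\mathcal B$ on the ball $B(x_Q,2s_q)$, we set
\[
\Psi_Q\bydef\chi_QV_Q-\mathcal B(\nabla\chi_Q\cdot V_Q).
\]
This field is solenoidal and supported in $\overline Q$, so it has zero mean in space. By \eqref{small} and Morrey's inequality,
\begin{equation}\label{PsiQ}
\begin{gathered}
|\Psi_Q-\chi_QV_Q|\le Cs_q^{-\frac12}\norm{V_Q}_6\mathbf 1_Q\le C_*\Lambda_q^{-\frac12}\mathbf 1_Q,\\
\norm{\nabla\Psi_Q}^2+s_q^2\norm{\partial_t\Psi_Q}^2\le C_*\Lambda_q^{-1}\norm{\mu_Q}_1.
\end{gathered}
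\end{equation}

\medskip\noindent\emph{Step 2. The concentrated force vanishes.}
Summing over the cylinders of generation $q$, define
\[
\phi_q\bydef\sum_Q\chi_Q\phi_Q\in[0,1],\qquad g_q\bydef\prod_{q'<q}(1-\phi_{q'}),\qquad\Psi_q\bydef\sum_Q(\varphi g_q)(t_Q,x_Q)\,\Psi_Q.
\]
We have $|\nabla\phi_q|\le C_*r_q^{-1}$ and $|\partial_t\phi_q|\le Cs_q^{-2}$, while $s_q/r_{q-1}\le2^{-0.03k_q}$. Hence $\varphi g_q$ oscillates by at most $C_*2^{-0.03k_q}$ on a cylinder of generation $q$. The cylinders have bounded overlap, and $\sum_{q<L}g_q\phi_q=1-g_L$. Thus \eqref{pointwise} and \eqref{PsiQ} give, for every $L\ge1$,
\begin{equation}\label{sum}
\Big|\sum_{q<L}\Psi_q-\varphi(1-g_L)\ee_i\Big|\le C\eta+C_*k_0^{-\frac14}.
\end{equation}

We now test the momentum equation with $\Psi_q$. By \eqref{PsiQ}, $\norm{\nabla\Psi_q}\le C_*\Lambda_q^{-1/2}$. As each $\Psi_Q$ has zero mean, Poincar\'e's inequality on each ball gives
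\[
\Big|\int u\cdot\partial_t\Psi_q\Big|\le C_*\Lambda_q^{-\frac12}\norm{\nabla u}.
\]
Since $u\otimes u$ is bounded in $L^{4/3}_tL^2$, we get $|\iint(\nabla d)^Th\cdot\Psi_q|\le C_*\Lambda_q^{-1/2}$. Summing in $q$ and using \eqref{sum}, we arrive at
\begin{equation}\label{conc}
\Big|\iint\varphi(1-g_L)\,h\cdot\partial_id\Big|\le C\eta+C_*k_0^{-\frac14}.
\end{equation}
We also note that, by \eqref{small},
\begin{equation}\label{meas}
\norm{1-g_L}_6\le\sum_q\norm{\phi_q}_6\le C_*k_0^{-\frac14}.
\end{equation}

\medskip\noindent\emph{Step 3. The high frequencies are confined.}
Let $d_k\bydef(\varrho_{2^{-k-1}}-\varrho_{2^{-k}})*d$. The kernel is radial, compactly supported and of zero mean, so it is the Laplacian of a smooth function supported in $B(0,2^{-k})$. By Lemma \ref{lem:reg}(iii), on a neighborhood $\Omega'$ of the spatial support of $\varphi$,
\begin{equation}\label{L1}
\norm{\nabla d_k(t)}_{L^1(\Omega')}\le C_*2^{-k}\qquad\text{for }t\in\mathcal G.
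\end{equation}
The bound on $\partial_td$ in $L^2_tL^{3/2}$ and Young's inequality give, for $0<\tau<1$,
\begin{equation}\label{frozen}
\int_0^T\norm{\nabla d_k(t+\tau)-\nabla d_k(t)}_{L^2(\Omega')}^2dt\le C\tau^22^{3k}.
\end{equation}

Let $k_q\le k<k_{q+1}$. Call $(t',x)$ \emph{regular} if $t'\in\mathcal G$ and $\theta(t',x,r_q)<\delta_0/2$. For large $k_0$, Lemma \ref{lem:reg}(ii) applies at such a point and gives $|\nabla d_k|\le C2^k(2^kr_q)^{-\alpha}$. Together with \eqref{L1},
\begin{equation}\label{regular}
\int_{\{x\in\Omega':\,(t',x)\text{ regular}\}}|\nabla d_k(t',x)|^2dx\le C_*2^{-0.05\alpha k_q}.
\end{equation}
If instead $t'\in\mathcal G$ and $(t',x)$ is not regular, Lemma \ref{lem:reg}(i) shows that $\theta(t',x,r)\ge\delta_0/8$ for all $r\in[r_q,s_q]$. Hence
\begin{equation}\label{log}
\int_{B(x,s_q)}\frac{e(t',y)}{r_q+|x-y|}dy\ge\frac{\delta_0}{32}\log\frac{s_q}{r_q}\ge\frac{k_q}C.
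\end{equation}

Now let $(t,x)\in\operatorname{supp}\varphi$, with $t\in\mathcal G'$ and $\phi_q(t,x)<1$. Some cylinder $Q$ containing $(t,x)$ then satisfies $G_{\eta,i}*\mu_Q(x)<\Lambda_q$. Since $G_{\eta,i}*\varrho_r\ge(r+|\cdot|)^{-1}$, the inequality \eqref{log} can hold for at most a fraction $C\Lambda_q/k_q\le\frac14$ of the times $t'\in(t,t+s_q^2)$ while $t'\in\mathcal G$. By the definition of $\mathcal G'$, the point $(t',x)$ is thus regular for at least half of the times in this interval. It follows that
\[
|\nabla d_k(t,x)|^2\le\frac4{s_q^2}\int_t^{t+s_q^2}\Big(|\nabla d_k(t,x)-\nabla d_k(t',x)|^2+\mathbf 1_{\rm regular}\,|\nabla d_k(t',x)|^2\Big)dt'.
\]
We integrate in $(t,x)$ and use \eqref{frozen}, \eqref{regular} and $s_q^42^{3k}\le2^{-0.3k_q}$. For $q<L$, the function $g_L$ vanishes where $\phi_q=1$. We obtain, for some $\beta>0$,
\begin{equation}\label{high}
\sum_{k_0\le k<k_L}\norm{\varphi\,g_L\nabla d_k}_{L^2(\mathcal G'\times\Omega)}\le C_*2^{-\beta k_0}.
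\end{equation}

\medskip\noindent\emph{Step 4. Conclusion.}
Let $d^\flat\bydef\varrho_{2^{-k_0}}*d$, so that $d-d^\flat=\sum_{k\ge k_0}d_k$. Choose $L$, depending on $\ell$, so large that $\sum_{k\ge k_L}\nabla d_k$ has norm at most $k_0^{-1}$ in $L^2((0,T)\times\Omega')$. The times outside $\mathcal G'$ contribute at most $CM^{-1/2}$ to the integral of $|\varphi||h||\nabla(d-d^\flat)|$. Therefore \eqref{conc} and \eqref{high} give
\[
\Big|\iint\varphi\,h\cdot\partial_id-\iint\varphi\,g_L\,h\cdot\partial_id^\flat\Big|\le C\big(\eta+M^{-\frac12}\big)+C_*k_0^{-\frac14}.
\]
As $\ell\to0$, $\nabla d^\flat$ converges in $L^2((0,T)\times\Omega')$ to $\varrho_{2^{-k_0}}*\nabla\bar d$. The latter converges to $\nabla\bar d$ as $k_0\to\infty$. By \eqref{meas} and $0\le g_L\le1$, we also have $(1-g_L)\nabla\bar d\to0$ in $L^2_{t,x}$ as $k_0\to\infty$, uniformly in $\ell$. Letting $\ell\to0$ and then $k_0\to\infty$, we find
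\[
\limsup_{\ell\to0}\Big|\iint\varphi\,\big(h\cdot\partial_id-\bar h\cdot\partial_i\bar d\big)\Big|\le C\big(\eta+M^{-\frac12}\big).
\]
Since $\eta$ and $M$ are arbitrary, \eqref{goal} follows.
\end{proof}

\appendix
\section{On approximate Ginzburg--Landau maps}

The following facts are essentially known. The monotonicity formula and a compactness version of (ii) are in \cite{LW}, and the use of $BMO$ goes back to Evans \cite{E}. We include a proof because we need a rate in (ii).

\begin{lemma}\label{lem:reg}
Let $d\in H^2(\Omega;\R^3)$ satisfy $|d|\le1$, and set $h=\Delta d+\ell^{-2}(1-|d|^2)d$. Suppose that $B(x,2R)\subset\Omega$ and $0<r\le R$. The following hold with constants independent of $\ell$.
\begin{enumerate}
\item[(i)] $\theta(x,r)\le2\theta(x,R)+4R\norm h^2$.
\item[(ii)] There are universal $\delta_0,\alpha>0$ such that, if $\theta(x,R)+R\norm h^2\le\delta_0$, then the mean oscillation of $d$ on $B(x,r)$ is at most $C(r/R)^\alpha$.
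\item[(iii)] $\norm{\Delta d}_{L^1(\Omega')}\le C_{\Omega'}(1+\norm e_1+\norm h)$ for every $\Omega'\Subset\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $x=0$ and write $B_r=B(0,r)$. Multiply the identity $\div(\nabla d\odot\nabla d-e\operatorname{Id})=(\nabla d)^Th$ by the position vector and integrate over $B_r$. Since $3e-|\nabla d|^2\ge e$, we get
\[
r\int_{\partial B_r}e-\int_{B_r}e\ge-r\int_{B_r}|h||\nabla d|.
\]
Hence $\partial_r\sqrt\theta\ge-(2r)^{-1/2}\norm h$, which gives (i).

The function $\zeta\bydef1-|d|^2\ge0$ solves
\begin{equation}\label{zeta}
-\Delta\zeta+2\ell^{-2}|d|^2\zeta=2|\nabla d|^2+2d\cdot h.
\end{equation}
Integrating against a cut-off function bounds $\ell^{-2}|d|^2\zeta$ locally in $L^1$. Since $|\Delta d|\le|h|+\ell^{-2}|d|^2\zeta+\ell^{-2}\zeta^2$, we obtain (iii).

For (ii), we rescale to $R=1$, which replaces $\ell$ by $\ell/R$. Set $\Theta(r)\bydef\theta(0,r)+r\norm h^2$ and $\delta\bydef\Theta(1)\le\delta_0$. The interior $H^2$ estimate at the scale $\min(\ell,1)$ and Morrey's inequality give
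\begin{equation}\label{holder}
|d(y)-d(y')|\le C\Big(\frac{|y-y'|}{\min(\ell,1)}\Big)^{\frac12}\qquad\text{for }y,y'\in B_1.
\end{equation}
This proves (ii) when $\ell$ is bounded below. We claim that there are universal $\kappa$, $\ell_0$ and $\delta_0$ such that
\begin{equation}\label{decay}
\Theta(\kappa)\le\delta/2\qquad\text{whenever }\ell\le\ell_0.
\end{equation}

By (i), $\theta(y,r)\le C\delta$ for $|y|\le\frac34$ and $r\le\frac14$. By \eqref{holder}, $\theta(y,\ell)\ge\zeta(y)^8/C$. So $\zeta\le C\delta^{1/8}\le\frac12$ on $B_{3/4}$. Let $\chi$ be a cut-off function equal to $1$ on $B_{1/2}$ and supported in $B_{5/8}$. Testing \eqref{zeta} with $\chi^2\zeta$, and using $\int_{B_1}\zeta^2\le4\ell^2\delta$, we get
\begin{equation}\label{radial}
\int_{B_{1/2}}\big(|\nabla\zeta|^2+\ell^{-2}\zeta^2\big)\le C\big(\ell+\delta^{\frac18}\big)\delta.
\end{equation}

Next, $w\bydef d\times\nabla d$ satisfies $\div w=d\times h$ and $|d|^2|\nabla d|^2=|w|^2+\frac14|\nabla\zeta|^2$. Let $v\bydef\chi(d-d_{B_1})$, where $d_{B_1}$ is the mean of $d$ on $B_1$. The bound on $\theta(y,r)$ and Poincar\'e's inequality give $\norm{\nabla v}^2+\norm v_{BMO}^2\le C\delta$. Set
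\[
w'\bydef\PP(v\times\nabla v),\qquad w''\bydef\nabla\Delta^{-1}(\mathbf 1_{B_1}d\times h),
\]
where $\PP$ acts on the index of the derivative. Since $\PP(a\nabla b)=[\PP,a]\nabla b$, we have $\norm{w'}\le C\delta$. Also $\norm{w''}_6^2\le C\delta$. The field $w-w'-w''$ is free of divergence and curl in $B_{1/2}$, so it is harmonic there. Therefore, for $\kappa\le\frac14$,
\[
\int_{B_\kappa}|w|^2\le C(\kappa^3+\delta+\kappa^2)\delta.
\]
With \eqref{radial}, this gives $\Theta(\kappa)\le C\big(\kappa+\kappa^{-1}(\ell+\delta^{1/8})\big)\delta$. Choosing $\kappa$, and then $\ell_0$ and $\delta_0$, proves \eqref{decay}.

We iterate \eqref{decay} as long as the rescaled value of $\ell$ stays below $\ell_0$, and use (i) at the other radii. This yields $\theta(0,r)\le C\max(r,\ell)^{\gamma}$ for some $\gamma>0$. If $\ell\le\sqrt r$, Poincar\'e's inequality bounds the mean oscillation on $B_r$ by $Cr^{\gamma/4}$. If $\ell>\sqrt r$, then \eqref{holder} bounds it by $Cr^{1/4}$.
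\end{proof}

\end{document}
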